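\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\1}{\mathbf 1}
\newcommand{\G}{\mathscr G}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\var}{Var}

\title{Smallest gaps of Wigner matrices without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

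\begin{document}
\maketitle

\begin{abstract}
We prove that the smallest gaps between eigenvalues of every generalized Wigner matrix with subexponential entries converge to a universal Poisson process. The result covers both symmetry classes and the whole spectrum, and the entries may take only two values. It removes the smoothness hypothesis from a theorem of Bourgade and proves a conjecture of Zhang.

The proof rests on a local limit theorem: resampling a sparse random set of entries smooths the joint law of finitely many gaps on submicroscopic scales. The same method gives level repulsion with the optimal exponent for discrete entries.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Small spacings in random spectra.}
The first limit laws for minimal spacings came from explicit formulas. Vinson \cite{Vin}, Soshnikov \cite{Sos}, and Ben Arous and Bourgade \cite{BB} treated determinantal models, including the GUE, whose smallest gap has order $N^{-4/3}$. Feng and Wei \cite{FW} treated circular $\beta$ ensembles. Feng, Tian and Wei \cite{FTW} treated the GOE, where the order is $N^{-3/2}$.

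Bourgade \cite{Bou} proved that these laws are universal in the bulk for generalized Wigner matrices whose normalized entries have a smooth density. The density has to be smooth on scale $N^{-1/4+\e}$ in the symmetric class and $N^{-1/3+\e}$ in the Hermitian class, and he asked whether this hypothesis is needed. For the largest gaps it is not, by work of Landon, Lopatto and Marcinek \cite{LLM}.

For the smallest gaps, the strongest result we know for atomic entries is due to Zhang \cite{Zha}. By matching many moments, he identified the law of the smallest bulk gap for Hermitian matrices whose entries charge sufficiently many separated points (ten are enough). His comparison works only above the scale $N^{-3/2}$, so it misses the symmetric class. He conjectured that the symmetric analogue holds and, more strongly, that two points suffice in both classes \cite[Section 1.3]{Zha}. For symmetric sign matrices even the order of the smallest gap appears to have been open: the estimates of Nguyen, Tao and Vu \cite{NTV} and of Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} give a lower bound $N^{-2+\oo(1)}$.

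We prove the strong form of Zhang's conjecture, together with convergence of the full process of small gaps and with no restriction to the bulk. Here is a special case of Theorem \ref{thm:main}.

\begin{theorem*}
Let $\la_1\le\dots\le\la_N$ be the eigenvalues of $N^{-1/2}M$, where $M$ is a uniformly random $N\times N$ symmetric matrix with entries $\pm1$. For every $x>0$,
$$
\lim_{N\to\infty}\PP\Big(N^{3/2}\min_{1\le i<N}(\la_{i+1}-\la_i)>x\Big)=e^{-x^2/16}.
$$
\end{theorem*}

\subsection{Results on the smallest gaps.}
We use the model of \cite{Bou}, without the smoothness condition.

\begin{definition}\label{def}
A real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) $N\times N$ matrix $H$ is a generalized Wigner matrix if the entries $(H_{ab})_{a\le b}$ are independent and centered and, for some fixed $c>0$,
$$
\sum_a\E|H_{ab}|^2=1,\qquad c\le N\,\E|H_{ab}|^2\le c^{-1},\qquad \PP(\sqrt N|H_{ab}|>x)\le c^{-1}e^{-x^c}\quad(x>0).
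$$
For $\beta=2$ and $a<b$, the real and imaginary parts of $H_{ab}$ are also required to be independent, each with variance at least $c/N$.
\end{definition}

Write $\la_1\le\dots\le\la_N$ for the eigenvalues, and set
$$
\rho(x)=\frac{\sqrt{(4-x^2)_+}}{2\pi},\qquad \mu(\rd x)=\frac{\beta\pi^2}{6}\rho(x)^{\beta+2}\,\rd x,\qquad
\chi^{(N)}=\sum_{i=1}^{N-1}\delta_{\big(N^{\frac{\beta+2}{\beta+1}}(\la_{i+1}-\la_i),\,\la_i\big)}.
$$

\begin{theorem}[Poisson limit]\label{thm:main}
For any sequence of generalized Wigner matrices of class $\beta\in\{1,2\}$, the point process $\chi^{(N)}$ converges in distribution, for the vague topology on $[0,\infty)\times\R$, to the Poisson process with intensity $u^\beta\,\rd u\,\mu(\rd x)$.
\end{theorem}

The density of $\mu$ is $(4-x^2)_+^{3/2}/(48\pi)$ for $\beta=1$ and $(4-x^2)_+^2/(48\pi^2)$ for $\beta=2$, in agreement with \cite[Theorem 1.2]{Bou}. Its total mass is $1/8$ and $32/(45\pi^2)$ respectively.

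\begin{corollary}[Smallest gaps]\label{cor:main}
Fix $k\ge1$ and an interval $I$ with $\mu(I)>0$; the choice $I=\R$ is allowed. Let $t_k$ be the $k$-th smallest of the gaps $\la_{i+1}-\la_i$ with $\la_i\in I$. Then
$$
\Big(\frac{\mu(I)}{\beta+1}\Big)^{\frac1{\beta+1}}N^{\frac{\beta+2}{\beta+1}}\,t_k
$$
converges in distribution to the law with density $\frac{\beta+1}{(k-1)!}x^{k(\beta+1)-1}e^{-x^{\beta+1}}$ on $\R_+$.
\end{corollary}

By rigidity, the condition $\la_i\in I$ can be replaced by $\alpha N\le i\le(1-\alpha)N$ for the corresponding $I$, which is the form conjectured in \cite{Zha}. Our argument uses the method of moments and gives no rate of convergence. In that respect it does not subsume the results of \cite{Bou} for smooth entries.

\subsection{Results on level repulsion.}
Define the rescaled gaps and their distance to the rest of the spectrum by
$$
s_i=N(\la_{i+1}-\la_i),\qquad r_i=\min(s_{i-1},s_{i+1}),\qquad 1\le i<N,
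$$
with $s_0=s_N=\infty$. Let $\varphi=e^{C_0(\log\log N)^2}$, where $C_0$ is the constant from Lemma \ref{lem:reg}.

\begin{theorem}[Level repulsion]\label{thm:rep}
There is $C_1>0$ such that, for all large $N$, all $1\le i<N$ and all $N^{-1/2}\le\delta\le g\le2$,
$$
\PP(s_i\le\delta)\le\varphi^{C_1}\delta^{\beta+1},\qquad
\PP(s_i\le\delta,\ r_i\le g)\le\varphi^{C_1}\delta^{\beta+1}g^{2\beta-1}.
$$
\end{theorem}

The exponent $\beta+1$ is the one of the Gaussian ensembles. Estimates with this exponent for smooth entries go back to Erd\H os, Schlein and Yau \cite{ESY10}. For symmetric matrices with discrete entries, the single gap bounds of \cite{NTV,CJMS} have exponent $1$, although they hold for much smaller $\delta$.

\subsection{Sketch of the proof.}
Throughout, $d=\beta+1$ and $N$ is large. The constants $c,C$ may depend on Definition \ref{def} and on fixed parameters and test functions. The letter $D$ stands for an arbitrarily large constant, and an event has \emph{overwhelming probability} if its probability is at least $1-N^{-D}$ for every $D$ and $N\ge N_0(D)$.

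Changing one entry of $H$ moves an eigenvalue by about $N^{-3/2}$. For $\beta=1$ this is the size of the smallest gap, so a Taylor expansion in one entry has no small parameter. We therefore do not compare different ensembles on that scale. We compare different scales for the same ensemble, through an estimate of the form
\begin{equation}\label{eq:heur}
\PP(s_{i_1}\le\delta,\dots,s_{i_k}\le\delta)\approx\varrho(i_1,\dots,i_k)\,\delta^{kd},\qquad N^{-1/2}\le\delta\le N^{-\e},
\end{equation}
where $\varrho$ does not depend on $\delta$.

\medskip\noindent{\it Smoothing by resampling.}
Resample each entry with probability $\tau^2/N$, where $\tau$ is a negative power of $\varphi$. This preserves the law of $H$, and eigenvalues move by much less than $1/N$. An isolated pair of close eigenvalues is then the spectrum of a $2\times2$ matrix that depends analytically on the new entries. The traceless part of this matrix is a vector in $\R^d$ whose length is the gap. We show that the joint characteristic function of $k$ such vectors is negligible at all frequencies between $\varphi^C$ and $N\varphi^{-C}$. This gives a precise version of (\ref{eq:heur}), Corollary \ref{cor:llt}.

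Below frequency $N^{1/2}$, the decay comes from the first order of perturbation theory. At higher frequencies, that term could be affected by arithmetic structure in the eigenvectors. We use the second order term instead, which only requires orthogonality, delocalization and rigidity.

\medskip\noindent{\it Identification of the limit.}
On the scale $\delta=N^{-\e}$ there are many small gaps, and the four moment method \cite{TV,EYYb} applies. A law of large numbers on this scale determines the averages of $\varrho$. By (\ref{eq:heur}), these averages are also the factorial moments on the scale $\delta=N^{-1/d}$. Theorem \ref{thm:rep} discards the pairs that are not isolated or lie very close to the edge.

\medskip
Several tools come from elsewhere. The reduction to a $2\times2$ matrix is analytic perturbation theory \cite{Kato}, and entrywise resampling of Wigner matrices was studied in \cite{BLZ}. Decoupling of quadratic forms is a form of Weyl differencing, used for symmetric matrices in \cite{CTV}. Our frequency-dependent use of it, with a Taylor expansion for the higher order terms, is modeled on the local limit theorems for subgraph counts of Berkowitz \cite{Ber} and Sah and Sawhney \cite{SS}. Lemma \ref{lem:triple} adapts the interlacing arguments of \cite{ESY10,NTV}. The law of large numbers follows the three-step strategy of \cite{ESY11}, with a Gaussian change of measure in place of the relative entropy estimate. Convexity of the log-gas was applied to gaps in \cite{EY,Joh}.

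\section{Sparse resampling}

\subsection{A priori estimates.}
``Self-adjoint'' means real symmetric if $\beta=1$ and Hermitian if $\beta=2$. Let $(B_e)_{e\in\mathscr E}$, $|\mathscr E|\le N^2$, be the standard Hilbert--Schmidt orthonormal basis of the real space of self-adjoint matrices. It consists of the matrices $\mathbf e_a\mathbf e_a^*$, $(\mathbf e_a\mathbf e_b^*+\mathbf e_b\mathbf e_a^*)/\sqrt2$ and, if $\beta=2$, $\ii(\mathbf e_a\mathbf e_b^*-\mathbf e_b\mathbf e_a^*)/\sqrt2$, for $a<b$. The coordinates in $H=\sum h_eB_e$ are independent.

Let $\hat i=\min(i,N+1-i)$ and define $\gamma_i\in[-2,2]$ by $\int_{-2}^{\gamma_i}\rho=i/N$. We call $H$ \emph{regular} if
\begin{enumerate}[(R1)]
\item $|\la_i-\gamma_i|\le\varphi N^{-2/3}\hat i^{-1/3}$ for all $i$;
\item every unit eigenvector satisfies $\|u\|_\infty^2\le\varphi/N$;
\item every interval of length $1/N$ contains at most $\varphi$ eigenvalues;
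\item $|h_e|\le\varphi N^{-1/2}$ for all $e$.
\end{enumerate}

\begin{lemma}\label{lem:reg}
For $C_0$ large enough, with overwhelming probability $H$ is regular and all its principal minors of sizes $N-1$ and $N-2$ satisfy {\rm(R2)}.
\end{lemma}

\begin{proof}
(R1) is \cite[Theorem 2.2]{EYY}, and (R4) follows from the tail assumption. Let $G=(H-z)^{-1}$ and let $m_{\rm sc}$ be the Stieltjes transform of $\rho$. By \cite[Theorem 2.1]{EYY}, with overwhelming probability $\max_{a,b}|G_{ab}-m_{\rm sc}\delta_{ab}|=\oo(1)$ uniformly for $|\re z|\le5$, $\im z=\eta:=\varphi^{1/2}/N$. Since $c\le|m_{\rm sc}|\le1$, the identity $G^{(a)}_{bb'}=G_{bb'}-G_{ba}G_{ab'}/G_{aa}$ extends this estimate to the minors. Now (R2) and (R3) follow from $\sum_{|\la_\alpha-\re z|\le\eta}|u_\alpha(a)|^2\le2\eta\im G_{aa}$, valid for any orthonormal eigenbasis.
\end{proof}

By (R3), for $x\in\R$ and $0<g\le1$,
\begin{equation}\label{eq:sum}
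\sum_{\alpha:\,N|\la_\alpha-x|\ge g}\frac1{N|\la_\alpha-x|}\le C\varphi(g^{-1}+\log N)\le\frac{\varphi^2}{2g}.
\end{equation}

\subsection{Perturbation theory.}
Fix a regular $H$ and an orthonormal eigenbasis $(u_\alpha)$, real if $\beta=1$. On all complex $N\times N$ matrices we use the norm
$$
\|V\|_*=N\max_{\alpha,\alpha'}|\langle u_\alpha,Vu_{\alpha'}\rangle|.
$$
By (R2), $\|B_e\|_*\le2\varphi$. Suppose $A$ is diagonal in this basis, and put $G=(A-z)^{-1}$ and $\Sigma=\sum_\alpha(N|\la_\alpha(A)-z|)^{-1}$. Then $\|VGV'\|_*\le\Sigma\|V\|_*\|V'\|_*$. Hence, if $\Sigma\|V\|_*<1$, the matrix $A+V-z$ is invertible and
\begin{equation}\label{eq:T}
(A+V-z)^{-1}=G-GTG,\qquad T=\sum_{n\ge0}(-VG)^nV,\qquad \|T\|_*\le\frac{\|V\|_*}{1-\Sigma\|V\|_*}.
\end{equation}

\begin{lemma}\label{lem:stab}
If $V$ is self-adjoint and $\|V\|_*\le b\le\varphi^{-5}$, then $N|\la_j(H+V)-\la_j(H)|\le\varphi^5b$ for all $j$.
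\end{lemma}

\begin{proof}
By (\ref{eq:sum}) and (\ref{eq:T}), for $0\le t\le1$ the spectrum of $H+tV$ lies in the open $\varphi^3b/N$-neighborhood of the spectrum of $H$. By (R3), the components of this neighborhood have length at most $2\varphi^4b/N$. Each $\la_j(H+tV)$ is continuous in $t$, so it stays in one component.
\end{proof}

\begin{lemma}[Effective matrix]\label{lem:eff}
Let $A=\sum a_\alpha u_\alpha u_\alpha^*$ with $a_1\le\dots\le a_N$. Assume $a_i=a_{i+1}=E$ and $\sum_{\alpha\ne i,i+1}(N|a_\alpha-E|)^{-1}\le\Lambda$. Let $U$ be the matrix with columns $u_i,u_{i+1}$ and let $R=\sum_{\alpha\ne i,i+1}u_\alpha u_\alpha^*/(a_\alpha-E)$. There is a holomorphic function $K$ from $\{\|V\|_*<1/(16\Lambda)\}$ to the $2\times2$ matrices such that:
\begin{enumerate}[(i)]
\item $\|K(V)\|\le1/\Lambda$;
\item the Taylor polynomial of degree two of $K$ at $0$ is $NU^*VU-NU^*VRVU$;
\item for self-adjoint $V$, the matrix $K(V)$ is self-adjoint, with eigenvalues $N(\la_j(A+V)-E)$, $j=i,i+1$.
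\end{enumerate}
\end{lemma}

\begin{proof}
On the circle $|z-E|=1/(2N\Lambda)$ we have $\Sigma\le6\Lambda$, so (\ref{eq:T}) holds with $\|T\|_*\le2\|V\|_*$. Let $P$ be the Riesz projection of $A+V$ for this circle. Since $GU=U/(E-z)$ and $U^*G=U^*/(E-z)$,
$$
S:=U^*PU={\rm Id}+\frac1{2\pi\ii}\oint\frac{U^*TU}{(z-E)^2}\rd z,\qquad
M:=NU^*(A+V-E)PU=\frac N{2\pi\ii}\oint\frac{U^*TU}{z-E}\rd z.
$$
Thus $\|S-{\rm Id}\|\le8\Lambda\|V\|_*\le1/2$ and $\|M\|\le4\|V\|_*$. Define $K=S^{-1/2}MS^{-1/2}$ by the binomial series; then (i) holds.

Insert $T=V-VGV+\cdots$ and compute residues. The linear term of $S$ vanishes, and $M=NU^*VU-NU^*VRVU+\cdots$. This proves (ii).

For self-adjoint $V$, no eigenvalue of $A+tV$, $0\le t\le1$, meets the circle. So $P$ is the spectral projection for the labels $i,i+1$, and the columns of $PUS^{-1/2}$ form an orthonormal basis of its range. In this basis $N(A+V-E)$ has matrix $K$.
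\end{proof}

\subsection{The noise.}
Let $h'_e$ be an independent copy of $h_e$, replaced by $0$ when its modulus exceeds $\varphi N^{-1/2}$. Let $\ell_e$ be uniform on $[0,1]$. All these variables are independent of each other and of $H$. For an interval $J\subset[0,1]$, set
$$
V_J=\sum_{e:\,\ell_e\in J}(h'_e-h_e)B_e.
$$
The matrix $H+V_J$ coincides, with overwhelming probability, with a matrix distributed as $H$. In the next two lemmas $H$ is fixed and regular.

\begin{lemma}\label{lem:size}
Let $N^{-1/2}\le\sigma\le1$ and $|J|\le\sigma^2/N$. Then $\PP(\|V_J\|_*>\varphi^3\sigma)\le e^{-\sqrt\varphi}$. The same bound holds for $\sum_e\epsilon_e(h'_e-h''_e)B_e$, where $h''$ is an independent copy of $h'$ and the $\epsilon_e$ are independent Bernoulli variables with parameters at most $\sigma^2/N$.
\end{lemma}

\begin{proof}
We have $\|H\|_*\le3N$ and $|\E h'_e|\le N^{-D}$, so $\|\E V_J\|_*\le4\sigma^2$. The second matrix is centered. In both cases, $N$ times a matrix element in the basis $(u_\alpha)$ is a sum of independent terms bounded by $4\varphi^2N^{-1/2}\le4\varphi^2\sigma$. Its variance is at most $4\varphi^2\sigma^2$, because $\sum_e|\langle u_\alpha,B_eu_{\alpha'}\rangle|^2\le1$. Bernstein's inequality and a union bound give a probability at most $CN^2e^{-c\varphi}$.
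\end{proof}

For a real linear form $\Gamma$ on self-adjoint matrices, let
$$
|\Gamma|_\infty=\max_e|\Gamma(B_e)|,\qquad |\Gamma|_2=\frac1N\Big(\sum_e\Gamma(B_e)^2\Big)^{1/2}=\sup_{W\neq 0}\frac{|\Gamma(W)|}{N\|W\|_{\rm HS}}.
$$
A real variable $y$ with $\var y\ge c/N$ and $\E|y|^3\le CN^{-3/2}$ satisfies, by Taylor's formula,
\begin{equation}\label{eq:one}
|\E e^{\ii\omega y}|\le1-c'\omega^2/N\qquad\text{for }|\omega|\le c'\sqrt N.
\end{equation}

\begin{lemma}\label{lem:lin}
Let $W=\sum_{e\in\mathscr E'}\epsilon_e(h'_e-y_e)B_e$, where $|\mathscr E\setminus\mathscr E'|\le3N$, the real variables $\epsilon_e,h'_e,y_e$ are all independent, and $\epsilon_e$ is Bernoulli with parameter at least $\sigma^2/(2N)$. If $|\Gamma|_\infty\le\min(N^{1/4}|\Gamma|_2,\sqrt N/\varphi)$, then
$$
|\E e^{\ii\Gamma(W)}|\le e^{-c\sigma^2|\Gamma|_2^2}.
$$
\end{lemma}

\begin{proof}
By (\ref{eq:one}) for $h'_e$, the coordinate $e$ contributes a factor of modulus at most $\exp(-c\sigma^2\Gamma(B_e)^2/N^2)$. Moreover $\sum_{e\in\mathscr E'}\Gamma(B_e)^2\ge(N^2-3N^{3/2})|\Gamma|_2^2$.
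\end{proof}

\section{Smoothing from a Fourier estimate}

\subsection{Result.}\label{sub:result}
Choose parameters $0<g\le1$ and $N^{-1/2}\le\tau\le g\varphi^{-12}$. Set
$$
\Lambda=\varphi^2/g,\qquad p=\tau^2/N,\qquad V=V_{[0,p]},\qquad \wt H=H+V,
$$
and write $\wt s_i,\wt r_i$ for the quantities $s_i,r_i$ associated with $\wt H$. Define the events
$$
\G_i=\{H\text{ is regular},\ s_i\le\varphi^9\tau,\ r_i\ge g\}.
$$
They depend only on $H$, and $\G_i\cap\G_{i+1}=\varnothing$. By Lemmas \ref{lem:reg}, \ref{lem:stab} and \ref{lem:size}, with overwhelming probability we have, for all $i$,
\begin{equation}\label{eq:good}
|\wt s_i-s_i|\le2\varphi^8\tau\le g,\qquad\text{and}\qquad \big(\wt s_i\le\tau,\ \wt r_i\ge2g\big)\ \Longrightarrow\ \G_i.
\end{equation}

Fix $k$, distinct indices $i_1,\dots,i_k$, and $H\in\bigcap_j\G_{i_j}$. Let $A$ be obtained from $H$ by moving both eigenvalues of each pair $\la_{i_j},\la_{i_j+1}$ to their midpoint $E_j$, keeping the eigenvectors. Then $\Delta=H-A$ satisfies $\|\Delta\|_*\le\varphi^9\tau/2$. By (\ref{eq:sum}), Lemma \ref{lem:eff} applies to $A$ and each of the $k$ pairs, with the above $\Lambda$. Denote the resulting objects by $U_j,R_j,K_j$.

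For a $2\times2$ matrix $K$, let $\Pi K=(K_{11}-K_{22},K_{12}+K_{21})$ if $\beta=1$, and append the coordinate $\ii(K_{12}-K_{21})$ if $\beta=2$. When $K$ is self-adjoint, $\Pi K\in\R^d$ and $|\Pi K|$ is the distance between its eigenvalues. On the event $\Omega=\{\|V\|_*\le\varphi^3\tau\}$ we can therefore define
$$
X=(X_1,\dots,X_k)\in\R^{kd},\qquad X_j=\Pi K_j(\Delta+V),\qquad\text{so that}\quad|X_j|=\wt s_{i_j}.
$$
Let $\psi(\theta)=\E[e^{\ii\langle\theta,X\rangle}\1_\Omega\mid H]$. Our main estimate will be used both for general $g,\tau$ and for the following choice, where $L\ge1$ is fixed:
\begin{equation}\label{eq:par}
g=\varphi^{-L},\qquad\tau=\varphi^{-3L-20},\qquad i_1,\dots,i_k\in\mathscr I:=\{1\le i<N:\hat i\ge N\varphi^{-L}\}.
\end{equation}

\begin{theorem}\label{thm:four}
For fixed $k$ and any $D$, we have $|\psi(\theta)|\le N^{-D}$ for large $N$, uniformly in the indices and in $H\in\bigcap_j\G_{i_j}$, in each of the following cases:
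\begin{enumerate}[(i)]
\item $\varphi^2/\tau\le|\theta|\le\sqrt N\varphi^{-3}$;
\item (\ref{eq:par}) holds and $\varphi^{C_2}\le|\theta|\le N\varphi^{-C_2}$, where $C_2=7L+45$.
\end{enumerate}
\end{theorem}

Let $\mathscr C$ be the algebra of smooth, compactly supported real functions on $[0,\infty)$ that are constant near $0$. For $f\in\mathscr C$ put $m(f)=\int_0^\infty f(u)u^\beta\rd u$.

\begin{corollary}[Local limit theorem]\label{cor:llt}
Assume (\ref{eq:par}). There are numbers $\varrho(i_1,\dots,i_k)$ such that, for any fixed $f_1,\dots,f_k\in\mathscr C$, uniformly in distinct $i_1,\dots,i_k\in\mathscr I$ and in $N^{-1/2}\le\delta\le1$,
$$
\E\prod_{j=1}^k\1_{\G_{i_j}}f_j(\wt s_{i_j}/\delta)=\delta^{kd}\Big(\varrho(i_1,\dots,i_k)\prod_{j=1}^km(f_j)+\OO(\varphi^C\delta)\Big).
$$
\end{corollary}

\begin{proof}
The function $F(x)=\prod_jf_j(|x_j|)$ on $(\R^d)^k$ is smooth and compactly supported. By Fourier inversion, on $\bigcap_j\G_{i_j}$,
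$$
\E[F(X/\delta)\1_\Omega\mid H]=\Big(\frac\delta{2\pi}\Big)^{kd}\int\widehat F(\delta\theta)\psi(\theta)\rd\theta.
$$
The region $|\theta|>N\varphi^{-C_2}$ contributes $\OO(N^{-D})$, since there $\delta|\theta|\ge\sqrt N\varphi^{-C_2}$ and $\widehat F$ decays rapidly. The region in Theorem \ref{thm:four}(ii) also contributes $\OO(N^{-D})$. On $|\theta|\le\varphi^{C_2}$ we have $\widehat F(\delta\theta)=|\mathbb S^{d-1}|^k\prod_jm(f_j)+\OO(\varphi^{C_2}\delta)$. Finally $\PP(\Omega^c\mid H)\le e^{-\sqrt\varphi}$. The claim follows with
$$
\varrho=\frac{|\mathbb S^{d-1}|^k}{(2\pi)^{kd}}\,\E\Big[\prod_j\1_{\G_{i_j}}\int_{|\theta|\le\varphi^{C_2}}\psi(\theta)\rd\theta\Big].\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:four}.}
From now until the end of this section, $H$ is fixed. Write $\theta=(\theta_1,\dots,\theta_k)$. Let $\Theta_j$ be the traceless self-adjoint $2\times2$ matrix such that $\langle\theta_j,\Pi K\rangle=\tr\Theta_jK$; its eigenvalues are $\pm|\theta_j|$. The phase is $\langle\theta,X\rangle=\Phi(\Delta+V)$, where $\Phi=\sum_j\tr\Theta_jK_j$. By Lemma \ref{lem:eff}(i) and Cauchy's estimates,
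\begin{equation}\label{eq:cauchy}
|\Phi^{(n)}(W_0)[W_1,\dots,W_n]|\le C|\theta|\Lambda^{n-1}\|W_1\|_*\cdots\|W_n\|_*,\qquad n\le3,\quad\|W_0\|_*\le\frac1{32\Lambda}.
\end{equation}

We use only a part of the noise, chosen according to the frequency. Let
$$
\nu=1,\quad\sigma=\varphi/|\theta|\quad\text{in case (i)},\qquad\qquad\nu=2,\quad\sigma^2=\varphi^2\Lambda/|\theta|\quad\text{in case (ii)}.
$$
We have $\Lambda\tau\le\varphi^{-10}$ in general and $\Lambda^3\tau=\varphi^{-14}$ in case (ii). Hence, in both cases,
\begin{equation}\label{eq:sigma}
\varphi^4N^{-1/2}\le\sigma\le\tau/2,\qquad|\theta|\Lambda^\nu(\varphi^3\sigma)^{\nu+1}\le\varphi^{-1}.
\end{equation}
Put $q=\sigma^2/N$ and split
$$
\Delta+V=V_0+W,\qquad V_0=\Delta+V_{(q,p]},\qquad W=V_{[0,q]}=\sum_ew_eB_e.
$$
Let $\mathscr F$ be generated by the set $S_0=\{e:\ell_e\in(q,p]\}$ and by $(h'_e)_{e\in S_0}$. Given $\mathscr F$, the $w_e$ are independent. They vanish on $S_0$, and each other coordinate is resampled with probability $q/(1-p+q)$. By Lemma \ref{lem:size} and the Chernoff bound, the events
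$$
\Omega_0=\{\|V_0\|_*\le\varphi^9\tau,\ |S_0|\le N\}\in\mathscr F,\qquad\Omega_1=\{\|W\|_*\le\varphi^3\sigma\}
$$
fail with probability $\OO(e^{-\sqrt\varphi})$. On $\Omega_0$, let $Q$ be the Taylor polynomial of degree $\nu$ of $W\mapsto\Phi(V_0+W)$. It is real on self-adjoint matrices. Let $n=\lceil(\log N)^2\rceil$.

\begin{lemma}[Polynomial phase]\label{lem:poly}
On $\Omega_0$, for every $\mathscr M\subset\mathscr E$ with $|\mathscr M|\le n$,
$$
\big|\E[e^{\ii Q(W)}\mid\mathscr F,(w_e)_{e\in\mathscr M}]\big|\le e^{-\varphi^{1/3}}.
$$
\end{lemma}

We assume this lemma and finish the proof. On $\Omega_0$, consider the holomorphic function
$$
\Psi(W)=\exp\big(\ii\Phi(V_0+W)-\ii Q(W)\big).
$$
By (\ref{eq:cauchy}) and (\ref{eq:sigma}), $|\Psi|\le2$ on the complex ball $\|W\|_*\le3\varphi^3\sigma$. So its Taylor polynomial $\Psi_n$ of degree $n$ satisfies $|\Psi-\Psi_n|\le3^{-n}$ on the ball $\|W\|_*\le\varphi^3\sigma$.

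This ball contains the polydisc $\max_e|w_e|\le N^{-3}$. Hence a monomial of degree $l$ in the $w_e$ has a coefficient of modulus at most $2N^{3l}$. There are at most $N^{2l}$ such monomials, so the moduli of all coefficients of $\Psi_n$ sum to at most $N^{6n}$. These coefficients are $\mathscr F$-measurable, and the random $w_e$ always satisfy $|w_e|\le1$. Therefore
$$
\psi(\theta)=\E[\1_{\Omega_0\cap\Omega_1}e^{\ii Q(W)}\Psi(W)]+\OO(e^{-\sqrt\varphi})
=\E[\1_{\Omega_0}e^{\ii Q(W)}\Psi_n(W)]+\OO(3^{-n}+N^{6n}e^{-\sqrt\varphi}).
$$
Each monomial involves at most $n$ coordinates. Conditioning on them and applying Lemma \ref{lem:poly}, we obtain
$$
|\psi(\theta)|\le C3^{-n}+CN^{6n}e^{-\varphi^{1/3}}.
$$
This is smaller than $N^{-D}$, because $\varphi$ exceeds every power of $\log N$. \qed

\subsection{Proof of Lemma \ref{lem:poly}.}
All probabilities here are conditional on $\mathscr F$ and $(w_e)_{e\in\mathscr M}$. The free coordinates form the set $\mathscr E'=\mathscr E\setminus(S_0\cup\mathscr M)$, which omits at most $N+n$ elements. Fix $j$ with $|\theta_j|\ge|\theta|/\sqrt k$.

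\medskip\noindent{\it The linear case $\nu=1$.}
Let $\Gamma=\Phi'(V_0)$. By (\ref{eq:cauchy}), $|\Gamma|_\infty\le C\varphi|\theta|$. The matrix $W_*=U_j\Theta_jU_j^*/|\theta_j|$ has $\|W_*\|_{\rm HS}=\sqrt2$ and $\|W_*\|_*\le N$. Lemma \ref{lem:eff}(ii) and (\ref{eq:cauchy}) give
$$
\Gamma(W_*)=2N|\theta_j|+\OO(N|\theta|\Lambda\varphi^9\tau)=2N|\theta_j|+\OO(N|\theta|/\varphi).
$$
So $|\Gamma|_2\ge c|\theta|$. Lemma \ref{lem:lin} applies and gives the bound $e^{-c\sigma^2|\theta|^2}=e^{-c\varphi^2}$.

\medskip\noindent{\it The quadratic case $\nu=2$. First step: decoupling.}
Let $S_1=\{e\in\mathscr E':\ell_e\le q/2\}$. Write the free part of $W$ as $W_1+W_2$, where $W_1$ collects the coordinates in $S_1$. Given $S_1$, the matrices $W_1$ and $W_2$ are independent. Let $W_1'$ be obtained from $W_1$ by replacing $h'$ with an independent copy $h''$, and set
$$
\overline W=W_1-W_1'=\sum_{e\in S_1}(h'_e-h''_e)B_e,\qquad\Gamma=\Phi''(V_0)[\,\cdot\,,\overline W].
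$$
Replacing $W_1$ by $W_1'$ changes $Q$ by $\Gamma(W_2)$ plus a term that does not involve $W_2$. The Cauchy--Schwarz inequality in $(S_1,W_2)$ thus yields
\begin{equation}\label{eq:dec}
|\E e^{\ii Q(W)}|^2\le\E\big|\E[e^{\ii\Gamma(W_2)}\mid S_1,\overline W]\big|.
\end{equation}
Each $e\in\mathscr E'$ belongs to $S_1$ independently, with probability between $q/2$ and $q$. By Lemma \ref{lem:size} and the Chernoff bound, outside an event of probability $2e^{-\sqrt\varphi}$,
\begin{equation}\label{eq:Wbar}
|S_1|\le N,\qquad\|\overline W\|_*\le\varphi^3\sigma.
\end{equation}
When $|S_1|\le N$, the conditional law of $W_2$ has the form required in Lemma \ref{lem:lin}. It remains to estimate the two norms of $\Gamma$.

\medskip\noindent{\it Second step: the Hessian at $0$.}
Let $x$ be a unit vector, real if $\beta=1$, with $\Theta_jx=|\theta_j|x$, and let $v=U_jx$. Choose a set $\mathscr A$ of $\lceil\varphi\rceil$ indices within distance $2\varphi$ of $i_j$, none of which belongs to one of the $k$ pairs. Since $i_j\in\mathscr I$, (R1) gives
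$$
N|\la_\alpha-E_j|\le C\varphi^{1+L/3}\le\Lambda,\qquad\alpha\in\mathscr A.
$$
The matrix $W_\alpha=u_\alpha v^*+vu_\alpha^*$ has $\|W_\alpha\|_{\rm HS}=\sqrt2$ and $\|W_\alpha\|_*\le N$. Moreover $U_j^*W_\alpha=xu_\alpha^*$, and $U_l^*W_\alpha=0$ for $l\ne j$. By Lemma \ref{lem:eff}(ii),
\begin{equation}\label{eq:hess}
\Phi''(0)[W_\alpha,\overline W]=-2N\re\tr\big(\Theta_jU_j^*W_\alpha R_j\overline WU_j\big)=-\frac{2|\theta_j|Y_\alpha}{\la_\alpha-E_j},\qquad Y_\alpha:=N\re\langle u_\alpha,\overline Wv\rangle.
\end{equation}

\medskip\noindent{\it Third step: the vector $Y=(Y_\alpha)_{\alpha\in\mathscr A}$ is not small.}
For $y\in\R^{\mathscr A}$ let $u_y=\sum_\alpha y_\alpha u_\alpha$. Then $\langle y,Y\rangle=\Gamma_y(\overline W)$, where
$$
\Gamma_y(W)=\tfrac N2\tr\big(W(u_yv^*+vu_y^*)\big).
$$
Orthogonality gives $|\Gamma_y|_2=|y|/\sqrt2$, and (R2) gives $|\Gamma_y|_\infty\le2\varphi|\mathscr A|^{1/2}|y|\le\varphi^2|y|$. By Lemma \ref{lem:lin} and (\ref{eq:sigma}), $|\E e^{\ii\langle y,Y\rangle}|\le e^{-c\sigma^2|y|^2}$ whenever $|y|\le\varphi/\sigma$. With an independent standard Gaussian vector $Z\in\R^{\mathscr A}$, we deduce
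\begin{equation}\label{eq:Y}
\PP(|Y|\le\sigma)\le2\,\E e^{-|Y|^2/(2\sigma^2)}=2\,\E e^{\ii\langle Z,Y\rangle/\sigma}\le2\,\E e^{-c|Z|^2}+2\,\PP(|Z|>\varphi)\le e^{-c'\varphi}.
\end{equation}

\medskip\noindent{\it Conclusion.}
Assume (\ref{eq:Wbar}) and $|Y|>\sigma$. Then $|Y_\alpha|\ge\sigma/\varphi$ for some $\alpha\in\mathscr A$. We test $\Gamma$ on $W_\alpha$, using (\ref{eq:hess}), and (\ref{eq:cauchy}) with $n=3$ to pass from $0$ to $V_0$:
$$
|\Gamma|_2\ge\frac{|\Gamma(W_\alpha)|}{\sqrt2N}\ge\frac{c|\theta|\sigma}{\varphi\Lambda}-C|\theta|\Lambda^2\cdot\varphi^9\tau\cdot\varphi^3\sigma\ge\frac{c|\theta|\sigma}{2\varphi\Lambda}.
$$
The last inequality uses $\Lambda^3\tau=\varphi^{-14}$. By (\ref{eq:cauchy}) we also have
$$
|\Gamma|_\infty\le C|\theta|\Lambda\varphi^4\sigma=C\varphi^5\Lambda^{3/2}|\theta|^{1/2}.
$$
This is at most $\varphi^C|\Gamma|_2$, and at most $\sqrt N/\varphi$ in the range (ii). Since $\sigma|\Gamma|_2\ge c\varphi$, Lemma \ref{lem:lin} bounds the inner expectation in (\ref{eq:dec}) by $e^{-c\varphi^2}$. Together with (\ref{eq:Y}), the right-hand side of (\ref{eq:dec}) is $\OO(e^{-\sqrt\varphi})$. \qed

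\section{Level repulsion}

\subsection{Three close eigenvalues.}
We use Esseen's inequality \cite{Ess}: a finite positive measure $\kappa$ on $\R^l$ satisfies
\begin{equation}\label{eq:ess}
\kappa(\{|x|\le r\})\le C_l\,r^l\int_{|\theta|\le1/r}|\widehat\kappa(\theta)|\rd\theta.
\end{equation}

\begin{lemma}\label{lem:triple}
For $1\le i\le N-2$ and $g\ge N^{-1/2}$, we have $\PP(N(\la_{i+2}-\la_i)\le g)\le\varphi^Cg^{3\beta}$.
\end{lemma}

\begin{proof}
Let $p_l(A)=\PP(N(\la_{i+l}(A)-\la_i(A))\le g)$, and let $A^{(b)}$ denote $A$ with row and column $b$ removed. We show that
\begin{equation}\label{eq:rec}
p_l(A)\le\varphi^Cg^{\beta l}\max_bp_{l-1}(A^{(b)})+N^{-D}
\end{equation}
for $(l,A)=(2,H)$ and $(l,A)=(1,H^{(a)})$. As $p_0=1$, this implies the lemma.

Suppose that the event defining $p_l(A)$ occurs and that $A$ and all $A^{(b)}$ satisfy (R2). Let $u$ be a unit eigenvector for $\la_i(A)$. By (R2), at least $N/(2\varphi)$ indices $b$ satisfy $|u(b)|^2\ge1/(2N)$. Fix such a $b$, and let $\xi$ and $u'$ be the $b$-th column of $A$ and the vector $u$, each with its $b$-th entry removed. Then
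$$
(A^{(b)}-\la_i(A))u'=-u(b)\xi.
$$
By interlacing, the eigenvalues of $A^{(b)}$ with labels $i,\dots,i+l-1$ lie in $[\la_i(A),\la_{i+l}(A)]$. Let $v_1,\dots,v_l$ be corresponding orthonormal eigenvectors, chosen as functions of $A^{(b)}$. The previous equation shows that $Y=(\sqrt N\langle v_j,\xi\rangle)_{j\le l}$, viewed in $\R^{\beta l}$, has $|Y|\le2g$. Counting the indices $b$ gives
$$
p_l(A)\le\frac{2\varphi}N\sum_b\PP\Big(N(\la_{i+l-1}(A^{(b)})-\la_i(A^{(b)}))\le g,\ A^{(b)}\text{ satisfies (R2)},\ |Y|\le2g\Big)+N^{-D}.
$$
Now condition on $A^{(b)}$, which is independent of $\xi$. For $|y|\le\sqrt N/\varphi$, the vector $\sum_jy_jv_j$ has Euclidean norm $|y|$ and supremum norm $\oo(1)$. So (\ref{eq:one}) bounds the characteristic function of $Y$ at $y$ by $e^{-c|y|^2}$. Then (\ref{eq:ess}) with $r=\varphi g$ gives $\PP(|Y|\le2g\mid A^{(b)})\le C(\varphi g)^{\beta l}$, which proves (\ref{eq:rec}).
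\end{proof}

\subsection{Proof of Theorem \ref{thm:rep}.}
Since $\delta\ge N^{-1/2}$, errors of size $N^{-D}$ are absorbed in all the bounds below. Let $\varphi^{12}\delta\le g'\le1$. Use the construction of Subsection \ref{sub:result} with $k=1$, isolation parameter $g'$, and $\tau=g'\varphi^{-12}\ge\delta$. Theorem \ref{thm:four}(i) and (\ref{eq:ess}) with $r=\varphi^3\delta$ show that, on $\G_i$,
$$
\PP(\wt s_i\le\delta\mid H)\le C(\varphi^3\delta)^d(\varphi^{14}/g')^d+N^{-D}\le\varphi^C(\delta/g')^d.
$$
Recall that $\wt H$ has the law of $H$ up to an error $N^{-D}$. By (\ref{eq:good}),
\begin{equation}\label{eq:iso}
\PP(s_i\le\delta,\ r_i\ge2g')\le\varphi^C(\delta/g')^d.
\end{equation}
If $\wt s_i\le\delta$ and $2g'\le\wt r_i\le4g'$, then (\ref{eq:good}) also gives $s_i+r_i\le6g'$. This event depends only on $H$, and its probability is bounded by Lemma \ref{lem:triple}. Hence
$$
\PP(s_i\le\delta,\ 2g'\le r_i\le4g')\le\varphi^C(\delta/g')^dg'^{\,3\beta}=\varphi^C\delta^dg'^{\,2\beta-1}.
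$$
We sum this over the values $g'=2^{-n}g/4$, $n\ge0$, that are at least $\varphi^{12}\delta$. The remaining event $\{s_i\le\delta,\ r_i\le4\varphi^{12}\delta\}$ has probability at most $\varphi^C\delta^{3\beta}\le\varphi^C\delta^dg^{2\beta-1}$, by Lemma \ref{lem:triple}. This proves the second bound of the theorem.

The first bound is trivial if $\delta>\varphi^{-12}$. Otherwise it follows from the second with $g=2$ and from (\ref{eq:iso}) with $g'=1$. \qed

\section{Smallest gaps}

\subsection{A law of large numbers.}
Fix a nonnegative $f_0\in\mathscr C$ supported in $[1,2]$, with $m(f_0)=1$. For a bounded Lipschitz function $a:\R\to\R$, and $\mathscr I$ as in (\ref{eq:par}), let
$$
Z_\delta(a)=\frac{F}{N\delta^d},\qquad F=\sum_{i\in\mathscr I}a(\gamma_i)f_0(s_i/\delta).
$$

\begin{proposition}\label{prop:lln}
Fix $l\ge2$. If $\e>0$ is small enough in terms of $l$, and $\delta=N^{-\e}$, then $\E|Z_\delta(a)-\int a\,\rd\mu|^l\to0$.
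\end{proposition}

The proof uses two known results. The first is the comparison theorem \cite[Proposition 2.10]{Bou}, a version of the four moment theorems of \cite{TV,EYYb} that holds for all indices. Suppose that, for two generalized Wigner matrices of the same class, the variables $\sqrt Nh_e$ have the same first three moments, and fourth moments that differ by at most $N^{-\xi}$, $\xi>0$. Then there is $c_0=c_0(\xi)>0$ with the following property. For fixed $n$, any indices $j_1,\dots,j_n$, and any smooth $\Theta$ whose derivatives of orders $0$ to $5$ are bounded by $M\ge1$, the two expectations of
\begin{equation}\label{eq:comp}
\Theta\big(N^{2/3}\hat j_1^{1/3}\la_{j_1},\dots,N^{2/3}\hat j_n^{1/3}\la_{j_n}\big)\qquad\text{differ by}\quad\OO(N^{-c_0}M^{10}).
\end{equation}

The second is the matching lemma \cite[Lemma 3.4]{EYYm}. Given a centered real variable with variance one and bounded fourth moment, and a small $t>0$, there is a variable $y$ with uniformly subexponential tails such that $\sqrt{1-t}\,y+\sqrt t\,Z$ has the same first three moments, and the same fourth moment up to $\OO(t)$. Here $Z$ is an independent standard Gaussian.

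\begin{proof}[Proof of Proposition \ref{prop:lln}]
Let $G$ be the GOE or GUE matrix, with density proportional to $e^{-\beta N\tr G^2/4}$. Write $\E_G$ for expectation over its spectrum, and let $t=N^{-1/5}$. Apply the matching lemma to each coordinate. We obtain a matrix $A$, independent of $G$, such that the normalized coordinates of $H^t=\sqrt{1-t}A+\sqrt tG$ match those of $H$ to third order, and to fourth order up to $\OO(t)$. Both $A$ and $G$ are generalized Wigner matrices up to a scalar factor $1+\OO(1/N)$. So with overwhelming probability they satisfy (R1) with $2\varphi$ in place of $\varphi$. We call such matrices rigid.

For a deterministic self-adjoint $M$, let $P(M)$ be the probability that the spectrum of $\sqrt{1-t}M+\sqrt tG$ satisfies $|F-\E_GF|>N^{3/4}$. By invariance of $G$, we may take $M$ diagonal with ordered entries. The Cauchy--Schwarz inequality, applied to the likelihood ratio of two shifted Gaussian measures, gives
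$$
P(M)\le P(M')^{1/2}\exp\Big(\frac{\beta N}{4t}\sum_i(\la_i(M)-\la_i(M'))^2\Big).
$$
If $M$ and $M'$ are rigid, the sum is at most $C\varphi^2N^{-4/3}\sum_i\hat i^{-2/3}\le C\varphi^2/N$.

When $M'$ is an independent copy of $G$, the matrix $\sqrt{1-t}M'+\sqrt tG$ is distributed as $G$. By Lemma \ref{lem:conc}, there is therefore a deterministic rigid $M'$ with $P(M')\le8e^{-cN^{1/4}}$. For rigid $A$ we conclude that
$$
P(A)\le3\exp(-cN^{1/4}/2+C\varphi^2N^{1/5})\le N^{-D}.
$$
Since $|F|\le CN$, this gives $\E_{H^t}(F-\E_GF)^2\le CN^{3/2}$.

We now apply (\ref{eq:comp}) to each term of $F$ and $F^2$. For indices in $\mathscr I$ we can take $M=C(\varphi^L/\delta)^5$. Thus
$$
\E_H(F-\E_GF)^2\le CN^{3/2}+CN^{2-c_0}(\varphi^L/\delta)^{50}.
$$
Using $|F|\le CN$ again,
$$
\E_H|Z_\delta(a)-\E_GZ_\delta(a)|^l\le C\delta^{-dl}\big(N^{-1/2}+N^{-c_0}(\varphi^L/\delta)^{50}\big),
$$
which tends to zero for small $\e$. Finally $\E_GZ_\delta(a)\to\int a\,\rd\mu$ by Lemma \ref{lem:mean}.
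\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}.}
Take the parameters (\ref{eq:par}) with $L=C_1+1$, where $C_1$ is the constant in Theorem \ref{thm:rep}. It suffices to prove convergence for $\wt H$. Theorem \ref{thm:rep} (up to a negligible error) and Proposition \ref{prop:lln} hold for $\wt H$, since it agrees with a copy of $H$ with overwhelming probability. Let $\xi_i=\1_{i\in\mathscr I}\1_{\G_i}$ and $\delta_*=N^{-1/d}\ge N^{-1/2}$. The first coordinates of the points of $\chi^{(N)}$ are the numbers $\wt s_i/\delta_*$.

\medskip\noindent{\it First step: removal of bad indices.}
Fix $T\ge1$ and $\e>0$. For $N^{-1/2}\le\delta\le N^{-\e}$, we claim that
\begin{equation}\label{eq:bad}
\sum_i\PP(\wt s_i\le T\delta,\ \xi_i=0)\le CN\delta^d/\varphi.
\end{equation}
There are at most $CN\varphi^{-L}$ indices outside $\mathscr I$, and for them we use the first bound of Theorem \ref{thm:rep}. For $i\in\mathscr I$, by (\ref{eq:good}) the event in (\ref{eq:bad}) forces $\wt r_i\le2\varphi^{-L}$, up to probability $N^{-D}$. The second bound of Theorem \ref{thm:rep} then applies, and (\ref{eq:bad}) follows.

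Since $N\delta_*^d=1$, inserting the weights $\xi_i$ changes the restriction of $\chi^{(N)}$ to $[0,T]\times\R$ with probability $\oo(1)$. The expected number of points in this set is at most $\varphi^C$. So by (R1) we may also replace the position of the $i$-th gap by $\gamma_i$ in any Lipschitz test function.

\medskip\noindent{\it Second step: factorial moments.}
Fix $f_1,\dots,f_k\in\mathscr C$ and bounded Lipschitz functions $a_1,\dots,a_k$. Let $\sum^*$ denote the sum over distinct $i_1,\dots,i_k\in\mathscr I$, and put
$$
\mathcal R_N=N^{-k}{\sum}^*\varrho(i_1,\dots,i_k)\prod_ja_j(\gamma_{i_j}).
$$
Corollary \ref{cor:llt} on the scale $\delta_*$ gives
\begin{equation}\label{eq:fact}
{\sum}^*\,\E\prod_j\xi_{i_j}a_j(\gamma_{i_j})f_j(\wt s_{i_j}/\delta_*)=\mathcal R_N\prod_jm(f_j)+\oo(1).
\end{equation}
To evaluate $\mathcal R_N$, choose $\e<1/(2kd)$ so small that Proposition \ref{prop:lln} holds with $l=2k$. Let $\delta=N^{-\e}$ and
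$$
Z'_j=\frac1{N\delta^d}\sum_i\xi_ia_j(\gamma_i)f_0(\wt s_i/\delta).
$$
We apply Corollary \ref{cor:llt} on the scale $\delta$ and bound the terms with repeated indices trivially:
$$
\E\prod_jZ_j'=\mathcal R_N+\OO(\varphi^C\delta+N^{-1}\delta^{-kd})=\mathcal R_N+\oo(1).
$$
By (\ref{eq:bad}), $Z'_j-Z_\delta(a_j)\to0$ in ${\rm L}^1$, where $Z_\delta$ is evaluated on $\wt H$. Also $|Z'_j|\le Z_\delta(|a_j|)$, which is bounded in ${\rm L}^{2k}$. Proposition \ref{prop:lln} and uniform integrability show that $Z'_j\to\int a_j\rd\mu$ in ${\rm L}^k$. Hence $\mathcal R_N\to\prod_j\int a_j\rd\mu$, and (\ref{eq:fact}) converges to
$$
\prod_{j=1}^k\iint f_j(u)a_j(x)\,u^\beta\rd u\,\mu(\rd x).
$$

\medskip\noindent{\it Third step: convergence in distribution.}
Let $\chi$ be the Poisson process of the theorem. Let $\phi$ be a finite sum of products $f(u)a(x)$, with $f\in\mathscr C$ and $a$ bounded and Lipschitz. These functions form an algebra. Expanding powers according to the coincidences among indices, the second step shows that every moment of $\sum_i\xi_i\phi(\wt s_i/\delta_*,\gamma_i)$ converges to the corresponding moment of $\int\phi\,\rd\chi$. The latter variable has a finite Laplace transform, so it is determined by its moments. With the first step, $\int\phi\,\rd\chi^{(N)}\to\int\phi\,\rd\chi$ in distribution.

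In particular $\chi^{(N)}([0,T]\times\R)$ is tight for each $T$. Uniform approximation then extends the convergence to every continuous compactly supported $\phi$. This proves Theorem \ref{thm:main}.

With overwhelming probability all eigenvalues lie in $[-3,3]$. Therefore, for any interval $I$, the count $\chi^{(N)}([0,x]\times I)$ converges to a Poisson variable with mean $\mu(I)x^d/d$. This is Corollary \ref{cor:main}. \qed

\appendix
\section{Appendix}

Both lemmas below concern the Gaussian ensembles. Their ordered eigenvalues have density proportional to $e^{-\mathscr H}$ on the convex set $\{\la_1<\dots<\la_N\}$, where
$$
\mathscr H=\frac{\beta N}4\sum_i\la_i^2-\beta\sum_{i<j}\log(\la_j-\la_i).
$$

\begin{lemma}\label{lem:conc}
Uniformly in $\delta>0$, we have $\PP_G(|F-\E_GF|>N^{3/4})\le4e^{-cN^{1/4}}$.
\end{lemma}

\begin{proof}
The Hessian of $\mathscr H$ is positive definite and satisfies $\mathscr H''[v,v]\ge\sum_i(v_{i+1}-v_i)^2/(\la_{i+1}-\la_i)^2$. For a smooth function $\Xi$ of the gaps, the Brascamp--Lieb inequality \cite{BL} therefore gives
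$$
\var\Xi\le\E\langle\nabla\Xi,(\mathscr H'')^{-1}\nabla\Xi\rangle\le\E\sum_i(s_i\partial_{s_i}\Xi)^2.
$$
For our $F$ we have $\sum_i(s_i\partial_{s_i}F)^2\le CN$. Let $M(t)=\E e^{t(F-\E F)}$. Taking $\Xi=e^{t(F-\E F)/2}$ gives $(1-Ct^2N)M(t)\le M(t/2)^2$. By iteration, for $|t|\le cN^{-1/2}$,
$$
M(t)\le\prod_{n\ge0}(1-Ct^2N4^{-n})^{-2^n}\le2.
$$
Markov's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem:mean}
If $\delta=\delta_N\to0$, then $\E_GZ_\delta(a)\to\int a\,\rd\mu$ for every bounded continuous $a$.
\end{lemma}

\begin{proof}
Write $\E_GZ_\delta(a)=\int a\,\rd\mu_N$, with $\mu_N$ a positive measure on $[-2,2]$. It is enough to prove that $\liminf\int a\,\rd\mu_N\ge\int a\,\rd\mu$ for continuous $a\ge0$ compactly supported in $(-2,2)$, and that $\limsup\mu_N(\R)\le\mu(\R)$.

Fix the midpoint $x$ of $\la_i,\la_{i+1}$ and all the other eigenvalues. As a function of $u=\la_{i+1}-\la_i>0$, the joint density is proportional to
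$$
u^\beta e^{-\beta Nu^2/8}\prod_{l\ne i,i+1}\big((\la_l-x)^2-u^2/4\big)_+^\beta.
$$
So $s_i$ has a density $s^\beta\mathfrak h_i(s)$ with $\mathfrak h_i$ nonincreasing. Consequently
\begin{equation}\label{eq:mono}
\delta^{-d}\,\E f_0(s_i/\delta)=\int f_0(u)u^\beta\mathfrak h_i(\delta u)\rd u\quad\text{is nonincreasing in $\delta$ and at most }\mathfrak h_i(0^+).
\end{equation}

\medskip\noindent{\it Lower bound.}
The gaps of the Gaussian ensembles follow the Gaudin--Mehta law in the bulk \cite{Meh,EY}. That is, for fixed $\eta>0$,
$$
\frac1N\sum_ia(\gamma_i)\E f_0(s_i/\eta)\to\int a(x)\rho(x)\int_0^\infty f_0\Big(\frac s{\eta\rho(x)}\Big)p_\beta(s)\,\rd s\,\rd x,
$$
where $p_\beta(s)/s^\beta\to\beta\pi^2/6$ as $s\to0$. Divide by $\eta^d$, use (\ref{eq:mono}), and let $\eta\to0$. This gives the lower bound.

\medskip\noindent{\it Total mass.}
By (\ref{eq:mono}), $\mu_N(\R)\le N^{-1}\sum_i\mathfrak h_i(0^+)$. Monotone convergence identifies this sum with an integral over configurations in which two eigenvalues coincide.

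For $\beta=1$, use the variables $y=\sqrt{N/2}\,\la$, in which $s_i=\sqrt{2N}(y_{i+1}-y_i)$. Let $\mathcal Z_{n_1,n_2}$ be the integral over $\R^{n_1+n_2}$ of $e^{-\sum q_jy_j^2/2}\prod_{j<l}|y_j-y_l|^{q_jq_l}$, with $n_1$ charges $q_j=1$ and $n_2$ charges $q_j=2$. Feng, Tian and Wei \cite[Lemma 1]{FTW} proved that $\mathcal Z_{N-2,1}=\mathcal Z_{N,0}/4$. Hence
$$
\sum_i\mathfrak h_i(0^+)=\frac{N(N-1)}{2N}\,\frac{\mathcal Z_{N-2,1}}{\mathcal Z_{N,0}}=\frac{N-1}8,
$$
and $\mu(\R)=1/8$.

For $\beta=2$, let $\phi_0,\dots,\phi_{N-1}$ be the orthonormal Hermite functions solving $-\phi_n''+N^2x^2\phi_n/4=N(n+\frac12)\phi_n$. Put $\mathcal K=\sum\phi_n^2$ and $\mathcal D=\sum(\phi_n')^2$. The determinantal formula for the two-point function gives
$$
\sum_i\mathfrak h_i(0^+)=N^{-3}\int\Big(\mathcal K\mathcal D-\big({\textstyle\sum}\phi_n\phi_n'\big)^2\Big)\le N^{-3}\int\mathcal K\mathcal D.
$$
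The sine kernel asymptotics with their derivatives (Plancherel--Rotach asymptotics, see \cite{Meh}) give $\mathcal K/N\to\rho$ and $\mathcal D/N^3\to\pi^2\rho^3/3$, locally uniformly in $(-2,2)$. Moreover
$$
N^{-3}\int\mathcal D=N^{-3}\sum_{n<N}\frac{N(2n+1)}4=\frac14=\frac{\pi^2}3\int\rho^3,
$$
so no mass of $\mathcal D/N^3$ escapes from $(-2,2)$. Finally $\mathcal K\le N$, because every $\phi$ in the span of the $\phi_n$ satisfies $\|\phi\|_\infty^2\le\|\phi\|_2\|\phi'\|_2\le N\|\phi\|_2^2$. Thus $N^{-4}\int\mathcal K\mathcal D\to\frac{\pi^2}3\int\rho^4=\mu(\R)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} G. Ben Arous, P. Bourgade, Extreme gaps between eigenvalues of random matrices, Ann. Probab. 41 (2013).
\bibitem{Ber} R. Berkowitz, A local limit theorem for cliques in $G(n,p)$, arXiv:1811.03527.
\bibitem{BLZ} C. Bordenave, G. Lugosi, N. Zhivotovskiy, Noise sensitivity of the top eigenvector of a Wigner matrix, Probab. Theory Related Fields 177 (2020).
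\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, J. Eur. Math. Soc. 24 (2022), arXiv:1812.10376.
\bibitem{BL} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, J. Funct. Anal. 22 (1976).
\bibitem{CJMS} M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, The least singular value of a random symmetric matrix, Forum Math. Pi 12 (2024).
\bibitem{CTV} K. Costello, T. Tao, V. Vu, Random symmetric matrices are almost surely nonsingular, Duke Math. J. 135 (2006).
\bibitem{ESY10} L. Erd\H os, B. Schlein, H.-T. Yau, Wegner estimate and level repulsion for Wigner random matrices, Int. Math. Res. Not. (2010).
\bibitem{ESY11} L. Erd\H os, B. Schlein, H.-T. Yau, Universality of random matrices and local relaxation flow, Invent. Math. 185 (2011).
\bibitem{EY} L. Erd\H os, H.-T. Yau, Gap universality of generalized Wigner and $\beta$-ensembles, J. Eur. Math. Soc. 17 (2015).
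\bibitem{EYYm} L. Erd\H os, H.-T. Yau, J. Yin, Universality for generalized Wigner matrices with Bernoulli distribution, J. Comb. 2 (2011).
\bibitem{EYYb} L. Erd\H os, H.-T. Yau, J. Yin, Bulk universality for generalized Wigner matrices, Probab. Theory Related Fields 154 (2012).
\bibitem{EYY} L. Erd\H os, H.-T. Yau, J. Yin, Rigidity of eigenvalues of generalized Wigner matrices, Adv. Math. 229 (2012).
\bibitem{Ess} C.-G. Esseen, On the concentration function of a sum of independent random variables, Z. Wahrsch. Verw. Gebiete 9 (1968).
\bibitem{FTW} R. Feng, G. Tian, D. Wei, Small gaps of GOE, Geom. Funct. Anal. 29 (2019), arXiv:1901.01567.
\bibitem{FW} R. Feng, D. Wei, Small gaps of circular $\beta$-ensemble, Ann. Probab. 49 (2021).
\bibitem{Joh} S. G. G. Johnston, Log-concavity and concentration bounds for $\beta$-ensemble gaps, arXiv:2601.04869.
\bibitem{Kato} T. Kato, Perturbation theory for linear operators, Springer, 1966.
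\bibitem{LLM} B. Landon, P. Lopatto, J. Marcinek, Comparison theorem for some extremal eigenvalue statistics, Ann. Probab. 48 (2020).
\bibitem{Meh} M. L. Mehta, Random matrices, third edition, Elsevier, 2004.
\bibitem{NTV} H. Nguyen, T. Tao, V. Vu, Random matrices: tail bounds for gaps between eigenvalues, Probab. Theory Related Fields 167 (2017).
\bibitem{SS} A. Sah, M. Sawhney, Local limit theorems for subgraph counts, arXiv:2006.11369.
\bibitem{Sos} A. Soshnikov, Statistics of extreme spacing in determinantal random point processes, Mosc. Math. J. 5 (2005).
\bibitem{TV} T. Tao, V. Vu, Random matrices: universality of local eigenvalue statistics, Acta Math. 206 (2011).
\bibitem{Vin} J. Vinson, Closest spacing of eigenvalues, Ph.D. thesis, Princeton University, 2001.
\bibitem{Zha} A. Zhang, Quantitative gap universality for Wigner matrices, arXiv:2507.20442.
\end{thebibliography}

\end{document}
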